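\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Mean}{\operatorname{Mean}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm d}

\title{Lamination by linear programming\\ and inequalities for the Hermite constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\it Abstract: Bacher's inequality between the Hermite constants $\gamma_{n-1}$ and $\gamma_n$ asserts that a certain sum is at least $1$. We show that the first term of this sum is already at least $(n+3)/5$. We also prove an inequality between $\gamma_{n-k}$ and $\gamma_n$ for every $2\le k\le n$, with a right-hand side of order $nk$. Its extreme case $k=n$ gives Klartag's bound $\Delta_n\ge cn^22^{-n}$, by a short proof without stochastic calculus.}

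\section{Introduction and main results}

The {\it minimum} $\min\Lambda$ of a lattice $\Lambda$ in the Euclidean space $\E^n$ is the least squared length of a non-zero vector, and $\det\Lambda$ is the squared covolume. {\it Hermite's constant} $\gamma_n$ is the largest value of $\min\Lambda/(\det\Lambda)^{1/n}$. With $V_n$ the volume of the unit ball, the best center density and the best density of a lattice packing are
$$\delta_n=2^{-n}\gamma_n^{n/2},\qquad \Delta_n=V_n\delta_n .$$
We put $d_n=2^n\Delta_n$. Bacher \cite{Ba} proved that, for $n\ge2$ and $h=\delta_{n-1}/(2\delta_n)$,
\begin{equation}\label{bacher}
d_{n-1}\sum_{j=1}^{\lfloor 1/h\rfloor}\Big(\sum_{l\mid j}\frac{\mu(l)}{l^{n-1}}\Big)(1-j^2h^2)^{(n-1)/2}\ \ge\ 1,
\end{equation}
where $\mu$ is the M\"obius function. This bounds $\gamma_n$ from below in terms of $\gamma_{n-1}$. All terms of the outer sum are non-negative. Our first result discards all but the first of them and replaces the right-hand side by a linear function of $n$. We give it in the three equivalent forms used in \cite{Ba}.

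\begin{thm}\label{one} For every $n\ge2$ we have
\begin{align*}
\text{(i)}&&2^{n-1}\Delta_{n-1}\left(1-\Big(\frac{\Delta_{n-1}V_n}{2\Delta_nV_{n-1}}\Big)^2\right)^{(n-1)/2}&\ge\frac{n+3}5,\\
\text{(ii)}&&2^{n-1}V_{n-1}\delta_{n-1}\left(1-\Big(\frac{\delta_{n-1}}{2\delta_n}\Big)^2\right)^{(n-1)/2}&\ge\frac{n+3}5,\\
\text{(iii)}&&V_{n-1}\left(\gamma_{n-1}-\Big(\frac{\gamma_{n-1}}{\gamma_n}\Big)^n\right)^{(n-1)/2}&\ge\frac{n+3}5 .
\end{align*}
For large $n$ the right-hand sides can be replaced by $e^{-3/2}n$.
\end{thm}

A lower bound for $\gamma_{n-1}$ can be used in place of its exact value.

\begin{thm}\label{function} Let $n\ge10$ and $\beta_n=\big((n+3)/(5V_{n-1})\big)^{2/(n-1)}$. If $0<x\le\gamma_{n-1}$ and $V_{n-1}x^{(n-1)/2}\ge4n$, then
$$\gamma_n\ge x\,(x-\beta_n)^{-1/n}.$$
\end{thm}

\begin{rem}\rm (i) Theorem \ref{one} is an equality for $n=2$. Starting from the known values of $\delta_2$, $\delta_8$ and $\delta_{24}$ (see \cite{CS,CK}), one gets the following lower bounds for $\delta_n$.
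$$\begin{array}{r|ccc}
n&\text{by (\ref{bacher})}&\text{by Theorem \ref{one}}&\text{laminated lattice}\\ \hline
3&0.1695&0.1764&0.1768\\
9&0.0388&0.0417&0.0442\\
25&0.657&0.697&0.707
\end{array}$$

(ii) Banihashemi and Khandani \cite{BK} had earlier used lamination to prove $\gamma_n^n\ge\frac{2n}{n+1}\gamma_{n-1}^{n-1}$, which they refined for large $n$. This inequality is slightly better than ours for $n=3$ and $n=9$, and it gives $0.693$ for $n=25$.

(iii) The quantity $e^{-3/2}n$ is the asymptotic lower bound of Coxeter, Few and Rogers \cite{CFR} for the density of a covering by equal balls. Their theorem provides a hole deep enough to separate two adjacent layers of a lamination. A lattice packing requires that all multiples of this hole, up to about the $(1/h)$-th, be well placed too. Our proof treats all layers at once.
\end{rem}

The gain of a factor $n$ comes from the $n$ parameters which describe a new basis vector. Adding $k$ dimensions simultaneously offers about $nk$ parameters, and we obtain the corresponding gain.

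Let $I_{n,k}(h)$ be the proportion of the unit ball of $\E^n$ lying at distance at least $h$ from a fixed linear subspace of codimension $k$. Let $p_k(t)$ be the probability that a Haar-random $k$-dimensional lattice has packing density at least $t2^{-k}$. We have $p_k(t)>0$ for $t<d_k$, and $p_k(1)\ge1/2$ by Siegel's mean value theorem. Put $V_0=\delta_0=d_0=1$.

\begin{thm}\label{many} Let $2\le k\le n$ and $0<t<d_k$. Then
$$2^n\Delta_n\,I_{n,k}(h)\ \ge\ p_k(t)^2\,\frac{nk}{50},\qquad\text{where}\quad h=\frac12\Big(\frac{t\,\delta_{n-k}}{V_k\,\delta_n}\Big)^{1/k}.$$
\end{thm}

\begin{cor}\label{ratio} (i) For fixed $k\ge1$ and $m\to\infty$,
$$\frac{\Delta_{m+k}}{\Delta_m}\ge(1-o(1))\ \delta_k\left(\frac{\pi}{\log(d_m/m)}\right)^{k/2}.$$

(ii) Let $n=m+k$ with $m\ge1$, $k\ge2$ and $nk\ge40000$. If $n\le2\pi e\gamma_m$, then
$$\Big(\frac{\gamma_n}{\gamma_m}\Big)^n\ge\Big(\frac{k}{2\pi e\gamma_m-m}\Big)^k .$$
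\end{cor}

For comparison, suppose that $\log d_m=o(m)$. Then $k$ applications of (\ref{bacher}) give (i) with $\log d_m$ in place of $\log(d_m/m)$, and with a constant smaller by the factor $\gamma_k^{k/2}$.

Inequality (\ref{bacher}) leads to the Minkowski--Hlawka bound. Our method leads to a quadratic bound, and it allows one to prescribe a section.

\begin{thm}\label{section} Let $\Lambda$ be any lattice of dimension $m\ge1$, let $k\ge3$ and $n=m+k$. There is an $n$-dimensional lattice which contains $\Lambda$ as a saturated sublattice, has the same minimum as $\Lambda$, and has density at least
$$\Big(1-\frac2k\Big)^k\big(n(n+1)-m(m+1)\big)\,2^{-n}.$$
The bound also holds for $m=0$, that is, $\Delta_n\ge(1-2/n)^n\,n(n+1)\,2^{-n}$ for $n\ge3$.
\end{thm}

\begin{rem}\rm The bound $\Delta_n\ge cn^22^{-n}$ is due to Klartag \cite{Kl}, who proved it with a stochastically evolving ellipsoid. Rezvyakova \cite{Re} showed that one can take $c=1/(2e)-o(1)$. A further factor $\log\log n$ was gained by Abuya, Gargava and Zhao \cite{AGZ} in infinitely many dimensions, and by Gargava, Gr\"obner and Simkin \cite{GGS} in all large dimensions. The case $m=0$ above is therefore not a new asymptotic record. What is new is the comparison between different dimensions and the freedom to prescribe $\Lambda$.

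We owe to \cite{Kl} the principle that each free parameter should absorb one pair of lattice points. We implement it with a relative version of Voronoi's decomposition into perfect cones, for which see \cite{Ma,Sch}. For $k=1$ this becomes a weighted Delaunay decomposition, in the spirit of \cite{CFR}.
\end{rem}

Section \ref{sdef} fixes notation. Section \ref{sext} states the central estimate, Theorem \ref{central}, and deduces Theorems \ref{one}, \ref{function} and \ref{section} from it. Section \ref{sproof} proves the central estimate. Section \ref{smany} proves Theorem \ref{many} and its corollary. Section \ref{sfinal} discusses sharpness and what remains open.

\section{Definitions}\label{sdef}

From now on $n=m+k\ge2$, with $m\ge0$ and $k\ge1$. We write $P[y]=y^tPy$ for a symmetric matrix $P$. The symbol $u_+^{a}$ means $u^a$ if $u>0$ and $0$ otherwise, also when $a=0$.

For a lattice $\Lambda\subset\E^m$ put $d(\Lambda)=V_m/\sqrt{\det\Lambda}$, with $\det\Lambda=1$ if $m=0$. A ball of radius $r$ whose center is uniformly distributed modulo $\Lambda$ contains on average $d(\Lambda)r^m$ lattice points. The number $d_m$ is the maximum of $d(\Lambda)$ subject to $\min\Lambda\ge1$.

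A {\it $k$-extension} of $\Lambda$ is a lattice $L\subset\E^m\times\E^k$ with $L\cap\E^m=\Lambda$. It is {\it admissible} if all vectors of $L\setminus\Lambda$ have length at least $1$. We put
$$\eta_k(\Lambda)=\inf\,(\det L/\det\Lambda)^{1/k},$$
the infimum being over admissible $k$-extensions. If $\min\Lambda\ge1$, every admissible extension has minimum at least $1$, and so
\begin{equation}\label{eta}
\gamma_n^n\ \eta_k(\Lambda)^k\ \det\Lambda\ \ge\ 1.
\end{equation}

A {\it random form} is a positive definite $k\times k$ matrix $P$ of determinant $1$, taken modulo $\mathrm{GL}_k(\Z)$ and distributed according to the invariant probability measure. It is the Gram matrix of a Haar-random lattice. For $k=1$ we have $P=1$. For $k\ge2$ and measurable $f\ge0$, Siegel's theorem \cite{Si} states that
\begin{equation}\label{siegel}
\Mean\sum_{y\in\Z^k\setminus\{0\}}f(P[y])=\int_{\E^k}f(|y|^2)\dd y .
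\end{equation}
Finally, slicing the unit ball gives
\begin{equation}\label{slice}
V_nI_{n,k}(h)=V_m\int_{|y|\ge h}(1-|y|^2)_+^{m/2}\dd y=kV_kV_m\int_h^\infty z^{k-1}(1-z^2)_+^{m/2}\dd z .
\end{equation}

\section{Admissible extensions}\label{sext}

The Gram matrix of a $k$-extension has
$$D=mk+\frac{k(k+1)}2$$
free entries. Put $\rho=D/k>1$ and
$$\Phi(u)=\rho\int_0^1\min(r^{\rho-1},u)\dd r=\begin{cases}\rho u-(\rho-1)u^{\rho/(\rho-1)}&\text{if }0\le u\le1,\\ 1&\text{if }u\ge1.\end{cases}$$
This function is non-decreasing and concave. Since $1-u^a<a\log(1/u)$ for $a>0$ and $0<u<1$, we have
\begin{equation}\label{phi}
\Phi(u)<u\Big(1+\log\frac1u\Big)\le\frac2{\sqrt e}\sqrt u\qquad(0<u<1).
\end{equation}
In particular $\Phi(u)\le\sqrt{2u}$ for all $u\ge0$.

\begin{thm}\label{central} Let $\Lambda$ be any $m$-dimensional lattice. Let $\mathcal E$ be an event of probability $p$ for a random form $P$ in $k$ variables, and put
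$$N(s)=\frac{d(\Lambda)}2\,\Mean\Big(1_{\mathcal E}\sum_{y\in\Z^k\setminus\{0\}}(1-sP[y])_+^{m/2}\Big).$$

(i) We have
$$p\,\eta_k(\Lambda)\le\int_0^\infty\min\Big\{p,\ \Phi\Big(\frac{N(s)}D\Big)\Big\}\dd s .$$

(ii) If $k=1$ and $p=1$, the denominator $D=n$ in this integral can be replaced by $\kappa=n(1+1/n)^{m/2}$.
\end{thm}

The number $N(s)$ counts, on average, the pairs of too short vectors in a random extension with $\det L=s^k\det\Lambda$. The usual averaging argument needs $N(s)<p$. Theorem \ref{central} says roughly that $N(s)$ may be of order $D$. We postpone its proof to Section \ref{sproof}.

\subsection{Proof of Theorem \ref{section}}

If $m\ge1$, scale $\Lambda$ to have minimum $1$. Take $p=1$ and put $\alpha=k/2>1$. By (\ref{siegel}) and (\ref{slice}),
$$N(s)=D\Big(\frac{s_1}s\Big)^\alpha,\qquad\text{where}\quad s_1^\alpha=\frac{d(\Lambda)V_n}{2DV_m}.$$
Theorem \ref{central} and (\ref{phi}) give
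$$\eta_k(\Lambda)<s_1\Big(1+\int_1^\infty s^{-\alpha}(1+\alpha\log s)\dd s\Big)=s_1\Big(\frac\alpha{\alpha-1}\Big)^2 .$$
Some admissible extension $L$ therefore satisfies
$$d(L)=d(\Lambda)\frac{V_n}{V_m}\Big(\frac{\det\Lambda}{\det L}\Big)^{1/2}\ge2D\Big(1-\frac2k\Big)^k .$$
Its minimum is at least $1$, with equality if $m\ge1$, so its density is at least $2^{-n}d(L)$. Finally, $2D=n(n+1)-m(m+1)$.\hfill$\Box$

\subsection{Proof of Theorems \ref{one} and \ref{function}}

\begin{prop}\label{step} Let $n=m+1\ge10$, and let $\Lambda$ be an $m$-dimensional lattice with $d=d(\Lambda)\ge4n$. Then $\eta_1(\Lambda)<1$ and
$$d\,\big(1-\eta_1(\Lambda)\big)^{m/2}\ \ge\ e^{-3/2}\Big(n+\frac{15}8\Big)\Big(1-0.61\,\frac{n^3}{d^3}\Big)\ \ge\ \frac{n+3}5 .$$
\end{prop}

\noindent{\bf Proof} Here $\rho=n$ and $N(s)=d\sum_{j\ge1}(1-j^2s)_+^{m/2}$, which vanishes for $s\ge1$. Put $q=\kappa/d\le\sqrt e\,n/d<1$ and $b=q^{2/m}$.

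For $s\le1-b$ we use $\Phi\le1$. For $1-b\le s\le1$ write $s=1-br^2$ with $0\le r\le1$. Bernoulli's inequality $1-j^2s\le(1-s)^{j^2}$ gives
$$\frac{N(s)}\kappa\le\frac1q\sum_{j\ge1}(qr^m)^{j^2}\le r^m+q^3\sum_{j\ge2}r^{mj^2}.$$
The concave function $\Phi$ lies below its tangent at $r^m$, where its value is $nr^m-mr^{m+1}$ and its slope is $n(1-r)$. Theorem \ref{central}(ii) thus yields
\begin{align*}
1-\eta_1(\Lambda)&\ge b-2b\int_0^1\Big(nr^m-mr^{m+1}+nq^3(1-r)\sum_{j\ge2}r^{mj^2}\Big)r\dd r\\
&\ge b\left(\frac{mn}{(m+2)(m+3)}-\frac{2nq^3}{m^2}\sum_{j\ge2}j^{-4}\right)
=\frac{b\,mn}{(m+2)(m+3)}\Big(1-\frac{2\epsilon}m\Big),
\end{align*}
where, since $m\ge9$,
$$\epsilon=\frac{(m+2)(m+3)}{m^2}\,(\zeta(4)-1)\,q^3\le0.61\,\frac{n^3}{d^3}<0.01 .$$
Raise this to the power $m/2$. Using $d\,b^{m/2}=\kappa$ and $(1-2\epsilon/m)^{m/2}\ge1-\epsilon$, we get
$$d\,(1-\eta_1(\Lambda))^{m/2}\ge n\Big(\frac m{m+3}\Big)^{m/2}(1-\epsilon).$$
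The inequality $\log(1+u)\le u-\frac{u^2}{2(1+u)}$, applied to $u=3/m$, shows that
$$n\Big(\frac m{m+3}\Big)^{m/2}\ge e^{-3/2}\,n\Big(1+\frac9{4(n+2)}\Big)\ge e^{-3/2}\Big(n+\frac{15}8\Big).$$
This proves the first inequality. The second follows from $0.99\,e^{-3/2}>0.22$ and $n\ge10$.\hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{function}} Scale a densest lattice $\Lambda$ of dimension $m=n-1$ to have determinant $x^{-m}$. Then $\min\Lambda\ge1$ and $d(\Lambda)=V_mx^{m/2}\ge4n$. Proposition \ref{step} gives $\eta_1(\Lambda)\le1-\beta_n/x$, and (\ref{eta}) gives $\gamma_n^n\ge x^n/(x-\beta_n)$.\hfill$\Box$

\begin{lem}\label{large} We have $d_m\ge4(m+1)$ for $m\ge9$.
\end{lem}

\noindent{\bf Proof} For $m\ge32$ this follows from Theorem \ref{section}, because $m(1-2/m)^m$ is increasing and exceeds $4$ at $m=32$.

For $m\le32$ the laminated lattices have center density at least $1/32$ (see \cite[Chapter 6]{CS}), so $d_m\ge2^{m-5}V_m$. At $m=9,10,11,12,32$ this exceeds $52,81,120,170,577$ respectively. Being log-concave in $m$, it exceeds $170$ for all $12\le m\le32$.\hfill$\Box$

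\medskip
\noindent{\bf Proof of Theorem \ref{one}} Put $m=n-1$ and $h^2=\gamma_m^m/\gamma_n^n=(\delta_m/2\delta_n)^2$. All three left-hand sides equal $d_m(1-h^2)^{m/2}$.

Let $n\ge10$, and let $\Lambda$ be a densest $m$-dimensional lattice, of minimum $1$. Then $h^2\le\eta_1(\Lambda)$ by (\ref{eta}), and Proposition \ref{step} applies by Lemma \ref{large}. This gives the bound $(n+3)/5$. It also gives $e^{-3/2}n$ for large $n$, since $n^3/d_m^3=O(n^{-3})$ by Theorem \ref{section}.

For $n\le9$ we use the classical values
$$\gamma_m^m=1,\ \tfrac43,\ 2,\ 4,\ 8,\ \tfrac{64}3,\ 64,\ 256\qquad(m=1,\dots,8)$$
and $\gamma_9^9\ge512$, see \cite{CS}. They give the following lower bounds.
$$\begin{array}{c|cccccccc}
n&2&3&4&5&6&7&8&9\\ \hline
d_m&2&3.62&5.92&9.86&14.8&23.8&37.7&64.9\\
1-h^2&1/4&1/3&1/2&1/2&5/8&2/3&3/4&1/2\\
d_m(1-h^2)^{m/2}&1&1.2&2&2.4&4.5&7&13&4
\end{array}$$
Each entry of the last row is at least $(n+3)/5$.\hfill$\Box$

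\section{Proof of Theorem \ref{central}}\label{sproof}

Admissible extensions form a convex set, on which we minimize a random linear function. At the minimum, the function is a positive combination of $D$ constraints. We compute the exact law of the suitably normalized coefficients. It shows that the total weight is spread over a number of constraints of order $D$, so that a much smaller number of short vectors cannot carry much of it.

\subsection{A decomposition into simplicial cones}

Let $X$ be the set of pairs $z=\pm(x,y)$ with $x\in\Lambda$ and $y\in\Z^k\setminus\{0\}$. Let $\mathcal V$ be the $D$-dimensional space of pairs $v=(A,T)$, where $A$ is a real $m\times k$ matrix and $T$ is a symmetric $k\times k$ matrix. We give it the scalar product
$$\langle(U,Y),(A,T)\rangle=2\tr(U^tA)+\tr(YT).$$
Put $\hat z=(xy^t,yy^t)\in\mathcal V$ and $S=T-A^tA$. The quadratic forms on $\Lambda\oplus\Z^k$ which extend that of $\Lambda$ are
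$$Q_v(z)=|x|^2+\langle\hat z,v\rangle=|x+Ay|^2+S[y].$$
Consider the non-empty closed convex set
$$\mathcal R=\{v\in\mathcal V\mid Q_v(z)\ge1\text{ for all }z\in X\}.$$

For $v\in\mathcal R$, the values of $Q_v$ at non-zero points of $\Lambda\oplus\Z^k$ have a positive lower bound. Hence $Q_v$ is positive semi-definite, and it is definite by Minkowski's convex body theorem. It thus defines an admissible extension, with $\det L/\det\Lambda=\det S$. Writing $\eta=\eta_k(\Lambda)$, we have
\begin{equation}\label{detS}
S>0,\qquad\det S\ge\eta^k\qquad\text{on }\mathcal R.
\end{equation}
Definiteness also shows that $\mathcal R$ is defined by finitely many inequalities near each of its points.

Call the extreme points of $\mathcal R$ {\it vertices}. For a vertex $v$, let $K_v$ be the cone generated by the finitely many $\hat z$ with $Q_v(z)=1$. These generators span $\mathcal V$, so there are countably many vertices. The cone $K_v$ is pointed, because $\tr(yy^t)>0$. By Farkas' lemma it consists of the $f\in\mathcal V$ for which $v$ minimizes $\langle f,\cdot\rangle$ on $\mathcal R$. Two distinct cones $K_v$ and $K_{v'}$ therefore meet only within the hyperplane $(v-v')^\perp$.

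Let $\mathcal H$ be the set of $f=(U,Y)\in\mathcal V$ with $Y$ positive definite, and write $U=-BY$. Every $K_v$ lies in the closure of $\mathcal H$. Conversely, for $f\in\mathcal H$ the function
$$\langle f,v\rangle=\tr(YS)+\tr\big(Y(A-B)^t(A-B)\big)-\tr(YB^tB)$$
has compact sublevel sets on $\mathcal R$, since $S>0$ there. It thus attains its minimum at a vertex, and the cones $K_v$ cover $\mathcal H$.

Let $\Gamma$ be the group of maps $(x,y)\mapsto(x+Wy,gy)$, where $W\in\mathrm{Hom}(\Z^k,\Lambda)$ and $g\in\mathrm{GL}_k(\Z)$ is congruent to the identity modulo $3$. It is torsion-free by Minkowski's lemma. Its action on the $\hat z$ extends to a linear action, given on $\mathcal H$ by
$$(B,Y)\mapsto\big((B-W)g^{-1},\,gYg^t\big).$$
The group $\Gamma$ permutes the forms $Q_v$ attached to vertices, and the cones $K_v$ with them. It does so freely, since a definite form has finitely many automorphisms.

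Choose one cone $K_v$ in each orbit, cut it into simplicial cones spanned by $D$ of its generators, and transport these by $\Gamma$. We obtain a family of simplicial cones which covers $\mathcal H$ with overlaps of measure zero. A set of representatives of these cones is a fundamental domain for $\Gamma$, up to a null set.

\subsection{The weights}

Consider on $\mathcal H$ the measure
$$\dd\nu=(\det Y)^{-\rho}\dd U\dd Y=\dd B\cdot(\det Y)^{-(k+1)/2}\dd Y .$$
It is $\Gamma$-invariant, and its last factor is the $\mathrm{GL}_k(\mathbf R)$-invariant measure on positive definite matrices. Let $\mathcal H_1$ be the part of $\mathcal H$ where $1\le\det Y\le2$. The quotient $\Gamma\backslash\mathcal H_1$ has finite measure, and we normalize it to be a probability space. On this space
$$P=(\det Y)^{1/k}\,Y^{-1}$$
is a random form in the sense of Section \ref{sdef}. Given $Y$, the matrix $B$ is uniformly distributed modulo $\mathrm{Hom}(\Z^k,\Lambda)$.

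Almost every $f\in\mathcal H$ is interior to exactly one simplicial cone $C\subset K_v$. Write
$$f=\sum_{i=1}^D\lambda_i\hat z_i,\qquad\lambda_i>0,\qquad z_i=\pm(x_i,y_i),$$
in terms of the generators of $C$, and define
$$w_i=\frac{\lambda_iY^{-1}[y_i]}k,\qquad\sigma(z)=\frac{1-|x+By|^2}{P[y]}\quad(z\in X).$$
The weights $w_i$ are positive. Their sum is $1$, because $Y=\sum\lambda_iy_iy_i^t$. All these constructions are compatible with the action of $\Gamma$.

\begin{lem}\label{dual} With $v=(A,T)$ as above,
$$\sum_{i=1}^Dw_i\,\sigma(z_i)\ \ge\ \eta+\frac{\tr\big(Y(A-B)^t(A-B)\big)}{k(\det Y)^{1/k}}\ \ge\ \eta .$$
\end{lem}

\noindent{\bf Proof} We have $1=Q_v(z_i)=|(x_i+By_i)+(A-B)y_i|^2+S[y_i]$. Multiply by $\lambda_i$ and sum over $i$. The mixed terms cancel, since $\sum\lambda_i(x_i+By_i)y_i^t=U+BY=0$. Hence
$$\sum_i\lambda_i\big(1-|x_i+By_i|^2\big)=\tr(YS)+\tr\big(Y(A-B)^t(A-B)\big).$$
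The left-hand side is $k(\det Y)^{1/k}\sum w_i\sigma(z_i)$. The arithmetic-geometric mean inequality and (\ref{detS}) give $\tr(YS)\ge k(\det Y)^{1/k}\eta$.\hfill$\Box$

\begin{lem}\label{beta} For every simplicial cone $C$ of our family, every $i$ and every $0\le\ell\le1$, the inequality $kw_i>\ell$ holds on a proportion $(1-\ell)^{\rho-1}$ of $C\cap\mathcal H_1$, measured by $\nu$.
\end{lem}

\noindent{\bf Proof} On $C$ the measure $\nu$ is proportional to $(\det Y)^{-\rho}\dd\lambda_1\cdots\dd\lambda_D$.

The matrix $Y'=\sum_{j\ne i}\lambda_jy_jy_j^t$ is positive definite. Otherwise all $y_j$ with $j\ne i$ would be orthogonal to some $\xi\ne0$. The $D-1$ independent vectors $\hat z_j$ would then lie in the subspace $\{(U,Y)\mid U\xi=0,\ Y\xi=0\}$, whose codimension is $n\ge2$.

Put $a=(Y')^{-1}[y_i]$ and $u=kw_i$. The formulas for a rank-one perturbation give
$$u=\frac{\lambda_ia}{1+\lambda_ia},\qquad\det Y=\frac{\det Y'}{1-u},\qquad\dd\lambda_i=\frac{\dd u}{a(1-u)^2}.$$
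The density of $u$ on $(0,1)$ is therefore proportional to
$$(1-u)^{\rho-2}\int_{1-u\,\le\,\det Y'\,\le\,2(1-u)}\frac{(\det Y')^{-\rho}}{a}\prod_{j\ne i}\dd\lambda_j .$$
The integrand is homogeneous of degree $1-k\rho=1-D$ in its $D-1$ positive variables. A change of scale shows that the integral does not depend on $u$. It is finite because $C\cap\mathcal H_1$ is part of a fundamental domain. So $u$ has density $(\rho-1)(1-u)^{\rho-2}$.\hfill$\Box$

\subsection{End of the proof}

{\bf Proof of (i)} Given $Y$ and $y\ne0$, the point $By$ is uniformly distributed modulo $\Lambda$. The condition $\sigma(z)>s$ means $|x+By|^2<1-sP[y]$. Hence
\begin{equation}\label{count}
\Mean\big(1_{\mathcal E}\ \#\{z\in X\mid\sigma(z)>s\}\big)=N(s).
\end{equation}
Put
$$G(s)=\Mean\Big(1_{\mathcal E}\sum_{i:\ \sigma(z_i)>s}w_i\Big).$$
Clearly $G(s)\le p$. Since the $z_i$ are distinct, Lemma \ref{beta} and (\ref{count}) also give
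\begin{align*}
G(s)&=\frac1k\int_0^1\Mean\big(1_{\mathcal E}\ \#\{i\mid kw_i>\ell,\ \sigma(z_i)>s\}\big)\dd\ell\\
&\le\frac1k\int_0^1\min\big\{D(1-\ell)^{\rho-1},\,N(s)\big\}\dd\ell=\Phi\Big(\frac{N(s)}D\Big).
\end{align*}
Assertion (i) follows, because by Lemma \ref{dual}
$$p\,\eta\le\Mean\Big(1_{\mathcal E}\sum_iw_i\max(\sigma(z_i),0)\Big)=\int_0^\infty G(s)\dd s .$$

\noindent{\bf Proof of (ii)} Let $k=1$ and $c_i=-x_i/y_i$. On $C\cap\mathcal H_1$ the point $B=\sum w_ic_i$ is uniformly distributed in the simplex with vertices $c_1,\dots,c_n$, whereas $A$ is constant. Lemma \ref{dual} reads
$$\eta\le\sum_iw_i\big(y_i^{-2}-|B-c_i|^2\big)-|A-B|^2 .$$
Let $c$ be the centroid of the simplex and $\Sigma=\sum|c_i-c|^2$. The mean of $w_i$ over the simplex is $1/n$. The mean of $w_iw_j$ is $1/(n(n+1))$ for $i\ne j$ and twice this for $i=j$. Taking means over the simplex, we obtain
$$\Mean|A-B|^2\ge\Mean|B-c|^2=\frac\Sigma{n(n+1)},\qquad\Mean\sum_iw_i|B-c_i|^2=\frac\Sigma{n+1}.$$
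Consequently $\sum w_i\sigma'(z_i)$ has mean at least $\eta$ on each simplex, where
$$\sigma'(z)=\frac{1-(1+1/n)\,|x+By|^2}{y^2}.$$
We repeat the proof of (i) with $\sigma'$ in place of $\sigma$. The right-hand side of (\ref{count}) becomes $(1+1/n)^{-m/2}N(s)$, which gives (ii).\hfill$\Box$

\section{Proof of Theorem \ref{many}}\label{smany}

Write $m=n-k$, $I=I_{n,k}$ and $p=p_k(t)$. Let $\Lambda$ be a densest $m$-dimensional lattice of minimum $1$, or $\Lambda=\{0\}$ if $m=0$. Define $s_0$ and $r$ by
$$s_0^{k/2}=\frac{\delta_m}{2^k\delta_n}=\frac{d_mV_n}{d_nV_m},\qquad V_kr^k=t .$$
Then $h=r\sqrt{s_0}$, and $\eta_k(\Lambda)\ge s_0$ by (\ref{eta}). Let $\mathcal E$ be the event that $P[y]\ge r^2$ for all $y\in\Z^k\setminus\{0\}$. Its probability is $p$. By (\ref{siegel}) and (\ref{slice}),
\begin{equation}\label{Nbound}
N(s_0s)\le\frac{d_m}2\int_{|y|\ge r}(1-s_0s|y|^2)_+^{m/2}\dd y=\frac{d_n}2\,s^{-k/2}\,I(h\sqrt s).
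\end{equation}

Suppose that $d_nI(h)<p^2nk/50$. If $h\ge1$, replace $h$ by a number slightly smaller than $1$. This preserves both the supposition and the upper bound for $N(s_0s)$ in (\ref{Nbound}). We may thus assume $0<h<1$.

By (\ref{slice}), the function $J(x)=I(\sqrt x)$ is proportional on $[0,1]$ to $\int_x^1z^{k/2-1}(1-z)^{m/2}\dd z$. The integrand is log-concave since $k\ge2$, hence so is $J$. Put $a=-h^2J'(h^2)/J(h^2)\ge0$. The tangent to $\log J$ at $h^2$ gives
$$I(h\sqrt s)\le I(h)\,e^{-a(s-1)}\le I(h)\,s^{-a}\qquad(s>0).$$
Letting $s\to0$ in the first inequality shows that $a\ge\log(1/I(h))$.

We have $d_n\ge n$ by Lemma \ref{large} and the table in Section \ref{sext}. Hence $I(h)<k/50$, and
$$\alpha:=\frac k2+a\ \ge\ \frac k2+\log\frac{50}k\ \ge\ 1+\log25\ >\ 4 .$$
As $D\ge nk/2$, inequality (\ref{Nbound}) now gives $N(s_0s)/D\le p^2s^{-\alpha}/50$. Theorem \ref{central}(i) and $\Phi(u)\le\sqrt{2u}$ yield
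$$1\le\frac{\eta_k(\Lambda)}{s_0}\le\int_0^\infty\min\Big\{1,\ \frac{s^{-\alpha/2}}5\Big\}\dd s=\frac{5^{-2/\alpha}}{1-2/\alpha}.$$
But $5^{-z}<1-z$ for $0<z\le1/2$, by convexity. This contradiction proves the theorem.\hfill$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{ratio}} For $k\ge2$, Theorem \ref{many} and (\ref{slice}) show that $h<1$ and
\begin{equation}\label{explicit}
t\,d_m\,h^{-k}\int_h^1z^{k-1}(1-z^2)^{m/2}\dd z\ \ge\ \frac{p_k(t)^2\,n}{50}.
\end{equation}

(i) Fix $k\ge2$ and $0<t<d_k$, and put $\xi=mh^2/2$. The left-hand side of (\ref{explicit}) is at most $t\,d_m\int_1^\infty u^{k-1}e^{-\xi u^2}\dd u$, which is $O(d_me^{-\xi})$ for $\xi\ge1$. Since $d_m/m\to\infty$ by Theorem \ref{section}, we conclude that
$$\xi\le(1+o(1))\log(d_m/m).$$
By the definition of $h$ and Stirling's formula,
$$\frac{\Delta_n}{\Delta_m}=\frac{V_n}{V_m}\,\frac t{2^kV_kh^k}=(1+o(1))\,\frac t{2^kV_k}\Big(\frac\pi\xi\Big)^{k/2}.$$
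Now let $t$ tend to $d_k=2^kV_k\delta_k$. For $k=1$ the same identity holds with $t=2$, and the bound on $\xi$ follows from Theorem \ref{one}.

(ii) Take $t=1$ and put $g=2\pi e\gamma_m$. We claim that $h^2\le1-m/g$. If $h^2\le k/n$, this follows from $g\ge n$. Otherwise the integrand in (\ref{explicit}) is decreasing on $[h,1]$, so that
$$d_m(1-h^2)^{m/2}\ge\frac{nh}{200}\ge\frac{\sqrt{nk}}{200}\ge1 .$$
The bound $V_j\le(2\pi e/j)^{j/2}$ gives $d_m\le(g/m)^{m/2}$, and the claim follows. Using this bound once more,
$$\Big(\frac{\gamma_m^m}{\gamma_n^n}\Big)^{1/k}=h^2V_k^{2/k}\le\frac{g-m}g\cdot\frac{2\pi e}k=\frac{g-m}{k\gamma_m},$$
which is the assertion.\hfill$\Box$

\section{Final remarks}\label{sfinal}

Proposition \ref{step} is optimal up to a factor $O(\log n)$. Indeed, an admissible $1$-extension whose layers are at distance $h<1$ exhibits a point at distance at least $\sqrt{1-h^2}$ from $\Lambda$. Thus $d(\Lambda)(1-\eta_1(\Lambda))^{m/2}$ is at most the covering density of $\Lambda$. By \cite{OA}, there are lattices of covering density $O(m\log m)$, and they can be scaled so that $d(\Lambda)\ge4n$. In the other direction, Proposition \ref{step} contains the asymptotic Coxeter--Few--Rogers bound for lattice coverings.

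This does not show that Theorem \ref{one} is nearly optimal. A densest lattice may have unusually deep holes, and it need not be a section of a densest lattice in the next dimension.

One would like to know that $\Delta_n\ge c\,\Delta_{n-1}$ for an absolute constant $c>0$, or that $\gamma_n\ge\gamma_{n-1}$ for large $n$. We have proved neither. Corollary \ref{ratio}(i) misses the first statement by the factor $\sqrt{\log(d_{n-1}/n)}$. To remove this factor by extending a densest lattice, one would have to show that its covering density is at least a constant times $d_{n-1}$.

\end{document}
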